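\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\qed{{\hfill $\Box$ \bigskip}}
\def\pf{\noindent{\bf Proof.} }
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\eps{\varepsilon}

\begin{document}

\title{\Large \bf Ancona's inequalities for random walks with unbounded
jumps and application to Martin boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G(x,y)$ be the Green function of a random walk with step
distribution $\mu$ on a non-elementary hyperbolic group. Ancona's
inequalities say that $G$ is almost multiplicative along geodesics.
Gou\"ezel showed that they hold if $\mu$ has superexponential tails and
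that they can fail if the tails are only exponential.

In this paper, we find the dividing line. The strong Ancona inequality
holds, and the Martin kernels are H\"older continuous, if and only if
$\mu(g)/G(e,g)$ decays exponentially in the length of $g$. The ordinary
inequality holds as soon as this ratio is bounded by a non-increasing
function $\theta(|g|)$ with $\sum n\theta(n)<\infty$, and this
condition on $\theta$ is optimal in every such group. The proofs use
the generalized 3G form $G(x,u)G(v,z)/G(x,z)$ to count the long jumps
of the conditioned walk.

As an application, we identify the Martin boundary with the Gromov
boundary for a class of walks which includes some with polynomial
tails. For symmetric walks we also treat the Green function at the
spectral radius. An extension to Markov chains on hyperbolic graphs is
given in the last section.
\end{abstract}

\section{Introduction}

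Ancona's inequalities are the basic tool in the potential theory of
hyperbolic groups. Let $\Gamma$ be a non-elementary hyperbolic group
with identity $e$ and a finite symmetric generating set $S$. Let
$d(x,y)=|x^{-1}y|$ be the word metric and let
$(x|z)_y:=\frac12(d(x,y)+d(z,y)-d(x,z))$ be the Gromov product. Let
$\mu$ be an {\it admissible} probability measure, that is, one whose
support generates $\Gamma$ as a semigroup. Put
$R:=1/\limsup_n\mu^{*n}(e)^{1/n}$, so that $R>1$. For $0<r\le R$, the
Green function and the Martin kernel are
$$
G(x,y)=G_r(x,y):=\sum_{n\ge0}r^n\mu^{*n}(x^{-1}y),
\qquad K(x,z):=\frac{G(x,z)}{G(e,z)}.
$$
The usual case is $r=1$. {\it Ancona's inequality} is the statement that
\begin{equation}\label{A}
G(x,z)\,\le\,C\,G(x,y)\,G(y,z)
\quad\mbox{whenever $y$ is on a geodesic from $x$ to $z$.}
\end{equation}

The strong form of (\ref{A}) compares four points. Given a geodesic
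$\gamma_0,\dots,\gamma_n$, define the {\it level} of $u\in\Gamma$ by
$\lambda(u):=(u|\gamma_n)_{\gamma_0}\in[0,n]$. Up to a bounded error,
this is the position of the projection of $u$ on the geodesic. The
{\it strong Ancona inequality} is the statement that there are
$C,\eps>0$ such that, for every geodesic,
\begin{equation}\label{SA}
\left|\frac{G(x,z)\,G(x',z')}{G(x,z')\,G(x',z)}-1\right|
\,\le\,C e^{-\eps(t-s)}
\end{equation}
whenever $\lambda(x),\lambda(x')\le s$, $\lambda(z),\lambda(z')\ge t$
and $t-s\ge C$.

Ancona \cite{A1,A2} proved (\ref{A}) for finitely supported $\mu$ and
$r<R$, and deduced that the Martin boundary is the Gromov boundary
$\partial\Gamma$ (see \cite{D} for free groups). H\"older continuity of
the Martin kernels was proved by Izumi, Neshveyev and Okayasu
\cite{INO}. Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{G1}
obtained (\ref{A}) and (\ref{SA}) at $r=R$ for finitely supported
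symmetric measures, on the way to the local limit theorem. Inequality
(\ref{A}) also underlies the study of the Green metric and harmonic
measure in \cite{BHM}.

For measures of infinite support the closest work is that of Gou\"ezel
\cite{G2}. He extended (\ref{A}) and (\ref{SA}) to measures with
superexponential tails. He also constructed measures with exponential
tails whose Martin boundary is not $\partial\Gamma$. On the other hand,
isotropic walks on trees can have much heavier tails and still have the
expected Martin boundary (Cartwright and Sawyer \cite{CS}). This leaves
the problem of deciding which measures satisfy the inequalities. As far
as we know, no criterion has been given. Our main result solves the
problem for the strong inequality.

\begin{thm}\label{t:main}
Let $\mu$ be admissible. Suppose that $0<r<R$, or that $r=R$ and $\mu$
is symmetric. Then the following are equivalent.
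\begin{description}
\item{(a)} There exist $C,\eps>0$ such that
$\mu(g)\le Ce^{-\eps|g|}\,G(e,g)$ for all $g\in\Gamma$.
\item{(b)} The strong Ancona inequality (\ref{SA}) holds.
\item{(c)} For every $x\in\Gamma$ there exist $C,\eps>0$ such that
$$
|K(x,z)-K(x,z')|\le Ce^{-\eps(z|z')_e},\qquad z,z'\in\Gamma .
$$
\end{description}
\end{thm}

Condition (a) needs only a lower bound on $G$, and such bounds are easy
to get. For instance, if $r\ge1$ and $\mu\ge e^{-\kappa}$ on $S$, then
an exponential moment of any order greater than $\kappa$ implies (a).

Much less is needed for (\ref{A}). Put
$$
\theta(t):=\sup_{|g|\ge t}\frac{\mu(g)}{G(e,g)},\qquad t>0 .
$$

\begin{thm}\label{t:weak}
\begin{description}
\item{(1)} Let $\mu$ be admissible and $0<r<R$. If
$\sum_n n\,\theta(n)<\infty$, then (\ref{A}) holds. If $\mu$ is
symmetric and $r=R$, then (\ref{A}) holds provided that
$\sum_n n^{2b-1}\theta(n)<\infty$, where $b\ge1$ depends only on
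$\Gamma$.
\item{(2)} Let $\vartheta$ be a positive non-increasing sequence with
$\sum_n n\,\vartheta(n)=\infty$, and let $r=1$. Then there is a
symmetric admissible $\mu$ on $\Gamma$ such that
$\theta(n)\le\vartheta(n)$ for all $n\ge2$ and (\ref{A}) fails.
\end{description}
\end{thm}

To explain where the ratio $\mu/G$ comes from, consider the walk
started at $x$ and conditioned to end at $z$. Its expected number of
jumps from $u$ to $v$ is $r\mu(u^{-1}v)$ times the generalized 3G form
$G(x,u)G(v,z)/G(x,z)$. Chen and Song \cite{ChS} used this form to
define non-local Kato classes, and Kim and Lee \cite{KL} estimated it
for stable processes in $\kappa$-fat open sets. One step in the proof
of \cite[Theorem 1.1]{KL} is the identity
\begin{equation}\label{KL}
\frac{G(x,u)G(v,z)}{G(x,z)}
=\frac{G(x,u)G(u,v)}{G(x,v)}\cdot\frac{G(x,v)G(v,z)}{G(x,z)}
\cdot\frac1{G(u,v)},
\end{equation}
which reduces the four-point form to two ordinary 3G forms. We take this
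idea from \cite{KL}. On a group, the first two factors are expected
numbers of visits, and we can bound their sums over balls without
knowing (\ref{A}). The third factor turns $\mu$ into $\mu/G$. Hence the
conditioned walk rarely makes a long jump when $\theta$ is small. A path
without long jumps needs exponentially many steps to go around a ball,
and this gives (\ref{A}).

Some further ideas come from elsewhere. Expressing (\ref{A}) as a bound
on the probability of avoiding a ball, and measuring paths in a
contracted metric, are as in \cite{GGPY}. Lemma \ref{l:sphere} is
Gou\"ezel's. The equivalence of (a) and (c) is an analogue of Kendall's
renewal theorem \cite{Ke}, and (a) resembles the mass gap condition of
Ornstein--Zernike theory (see \cite{AIOV}).

As an application, we show that under the assumptions of Theorem
\ref{t:weak}(1) the Martin compactification is
$\Gamma\cup\partial\Gamma$ and every boundary point is minimal. We also
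show that H\"older continuity of the Martin kernels at $r=1$ forces an
exponential moment. Two questions are not settled here. We do not
characterize the individual measures satisfying (\ref{A}), and at $r=R$
our sufficient conditions require symmetry.

Section 2 recalls the facts we need about hyperbolic groups and
conditioned walks. Theorem \ref{t:weak} is proved in section 3 and
Theorem \ref{t:main} in section 4. Section 5 contains conditions stated
in terms of $\mu$ alone and the description of the Martin boundary.
Section 6 treats chains without group invariance.

The letters $c$ and $C$ stand for positive constants which may differ
from line to line. They may depend on $\Gamma,S,\mu,r$, but not on the
points or geodesics under consideration. We write $f\asymp g$ if
$cg\le f\le Cg$, and $B(y,m)$ for the closed ball of radius $m$ about
$y$.

\section{Preliminary}

We refer to \cite{GH} for hyperbolic groups. Fix $\delta>0$ such that
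\begin{equation}\label{hyp}
(x|z)_y\ge\min\{(x|u)_y,(u|z)_y\}-\delta
\quad\mbox{for all }x,y,z,u,
\end{equation}
and fix an integer $D>2\delta$. The distance from $y$ to any geodesic
from $x$ to $z$ equals $(x|z)_y$ up to a bounded error.

\begin{lemma}\label{l:geo}
\begin{description}
\item{(1)} Let $\alpha>0$ satisfy $e^{2\alpha\delta}\le2$. For all $y$
and $x_0,\dots,x_\ell$ with $\ell\ge1$,
$$
e^{-\alpha(x_0|x_\ell)_y}\le2\sum_{i<\ell}e^{-\alpha(x_i|x_{i+1})_y}.
$$
\item{(2)} The level $\lambda$ associated with a geodesic $\gamma$ is
$1$-Lipschitz, and $\lambda(\gamma_i)=i$. If $\lambda(u)\le i-D$ and
$\lambda(v)\ge i+D$, then $(u|v)_{\gamma_i}\le2\delta$.
\end{description}
\end{lemma}
\pf (1) This is the usual chain lemma. Let $\Sigma$ be the sum. Choose a
step such that the terms before it and the terms after it each add up
to at most $\Sigma/2$. By induction, each of the at most three resulting
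pieces has $e^{-\alpha(\cdot|\cdot)_y}\le\Sigma$ between its ends. Now
apply (\ref{hyp}) twice.

(2) The first two assertions are immediate. With $y=\gamma_i$ we have
$(u|\gamma_0)_y-(u|\gamma_n)_y=i-\lambda(u)$. Hence $(u|\gamma_0)_y\ge D$,
and likewise $(v|\gamma_n)_y\ge D$. Since $(\gamma_0|\gamma_n)_y=0$, two
applications of (\ref{hyp}) give the claim. \qed

We will use two known facts in the case $r=R$.
\begin{description}
\item{(F1)} (\cite[Lemma 2.4]{G1}) There is $C$ such that for all
$u,v\in\Gamma$ some $a$ with $|a|\le C$ satisfies $|uav|\ge|u|+|v|$.
\item{(F2)} (Rapid decay, \cite{dH,J}) There are $C,\sigma>0$ such that,
if $f$ is supported in $B(e,m)$ with $m\ge1$, then convolution by $f$
has norm at most $Cm^\sigma\|f\|_2$ on $\ell^2(\Gamma)$.
\end{description}

Since $\Gamma$ is non-amenable, $R>1$ and $G_r$ is finite for every
$r\le R$ (see \cite[Theorem 7.8 and Corollary 12.5]{W}). Put
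$p(u,v):=r\mu(u^{-1}v)$ and $G_0:=G(e,e)\ge1$. The {\it weight} of a
finite path $(X_0,\dots,X_\ell)$ is $\prod_{i<\ell}p(X_i,X_{i+1})$, so
$G(x,z)$ is the total weight of the paths from $x$ to $z$. Dividing by
$G(x,z)$ gives a probability measure $\P_{x,z}$ on these paths, which
we call the {\it bridge} from $x$ to $z$.

Weights are multiplicative under concatenation. Thus, given the path up
to a stopping time $T\le\ell$, the rest has law $\P_{X_T,z}$. Similarly,
given the parts before the first visit and after the last visit to a
set, the part in between is a bridge. If $N(B)$ is the number of visits
to $B$, then
\begin{equation}\label{visit}
\E_{x,z}N(B)=\sum_{u\in B}\frac{G(x,u)G(u,z)}{G(x,z)},\qquad
\P_{x,z}(\mbox{visit }y)=\frac{G(x,y)G(y,z)}{G_0\,G(x,z)}.
\end{equation}
In particular,
\begin{equation}\label{3G}
G(x,y)G(y,z)\le G_0\,G(x,z)\quad\mbox{for all }x,y,z.
\end{equation}
By admissibility $G(e,s)\ge c$ for $s\in S$, so (\ref{3G}) yields the
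Harnack inequality
\begin{equation}\label{H}
G(x',z')\le e^{C(d(x,x')+d(z,z'))}\,G(x,z).
\end{equation}
Consequently, if (\ref{A}) holds, then for each $A$ we have
\begin{equation}\label{A2}
G(x,z)\asymp G(x,y)G(y,z)\quad\mbox{whenever }(x|z)_y\le A,
\end{equation}
with constants depending on $A$.

Put $H(g):=G(e,g)G(g,e)$.

\begin{lemma}\label{l:H}
Let $0<r\le R$. If (\ref{A}) holds, then $H(g)\le Ce^{-c|g|}$.
\end{lemma}
\pf By (\ref{visit}), $H(g)=G_0^2\,\P_{e,e}(\mbox{visit }g)$. Paths are
finite, so $h_n:=\max_{|g|=n}H(g)$ tends to $0$. By (\ref{A}),
$h_{n+m}\le Ch_nh_m$. These two facts imply exponential decay. \qed

The next lemma is Lemma 2.5 of \cite{G1}. We repeat its proof because
$\mu$ has finite support there.

\begin{lemma}\label{l:sphere}
For $r=R$ we have $\sum_{|g|=k}H(g)\le C$ for all $k$.
\end{lemma}
\pf Let $R/2\le r<R$ and $U_k:=\sum_{|g|=k}H(g)$. The constants below do
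not depend on $r$. For $|u|=k$ and $|v|=l$, take $a$ as in (F1). Then
$H(u)H(v)\le CH(uav)$ by (\ref{3G}). The point $u$ is within bounded
distance of the $k$-th point of a geodesic from $e$ to $uav$, so the map
$(u,v)\mapsto uav$ has bounded multiplicity. Therefore
$U_kU_l\le C\sum_{0\le i\le C}U_{k+l+i}$. Since
$\sum_kU_k=\sum_n(n+1)r^n\mu^{*n}(e)<\infty$, the maximum $U_*$ of the
$U_k$ is finite. It satisfies $U_*^2\le CU_*$, so $U_*\le C$. Let
$r\uparrow R$. \qed

\section{Four-point estimate and Ancona's inequality}

Until the proof of Theorem \ref{t:weak}(2), we assume that $r<R$, or
that $r=R$ and $\mu$ is symmetric. Put $b:=1$ in the first case and
$b:=2\sigma+2$ in the second. We begin with an integrated 3G inequality
which needs no assumption on the tails of $\mu$.

\begin{lemma}\label{l:occ}
For all $x,y,z\in\Gamma$ and $m\ge1$,
$$
\sum_{u\in B(y,m)}\frac{G(x,u)G(u,z)}{G(x,z)}\le Cm^b .
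$$
\end{lemma}
\pf Put $B:=B(y,m)$. The left side is $\E_{x,z}N(B)$. The part of the
path between its first and last visits to $B$ is a bridge, so we may
assume that $x,z\in B$. Then $G(x,z)\ge e^{-Cm}$ by (\ref{H}).

Suppose $r<R$, and fix $t>1$ with $tr<R$. Let $\ell$ be the number of
steps of the path. By (\ref{H}) for $G_{tr}$,
$$
\E_{x,z}\,t^{\ell}=G_{tr}(x,z)/G(x,z)\le e^{Cm}.
$$
Jensen's inequality gives $\E_{x,z}\ell\le Cm$, and $N(B)\le\ell+1$.

Suppose $r=R$ and $\mu$ is symmetric. Let ${\bf M}$ be the matrix
$(G(u,v))_{u,v\in B}$. By (F2) and Lemma \ref{l:sphere}, its norm on
$\ell^2(B)$ satisfies
$$
1\le\|{\bf M}\|\le Cm^\sigma\Big(\sum_{|g|\le2m}G(e,g)^2\Big)^{1/2}
\le Cm^{\sigma+1/2}.
$$
Counting non-decreasing $j$-tuples of times at which the path is in $B$,
we get
$$
\frac{(\E_{x,z}N(B))^j}{j!}\le\E_{x,z}\binom{N(B)+j-1}{j}
=\frac{{\bf M}^{j+1}(x,z)}{G(x,z)}\le e^{Cm}\|{\bf M}\|^{j+1}.
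$$
Taking $j=\lceil m\rceil$ gives
$\E_{x,z}N(B)\le Cm\|{\bf M}\|^2\le Cm^b$. \qed

\begin{lemma}\label{l:four}
For all $x,y,z\in\Gamma$, $m\ge1$ and $L>0$,
$$
\sum_{u,v\in B(y,m),\ d(u,v)\ge L}
\frac{G(x,u)\,p(u,v)\,G(v,z)}{G(x,z)}\le Cm^{2b}\,\theta(L).
$$
\end{lemma}
\pf Use (\ref{KL}) and the bound $p(u,v)/G(u,v)\le r\theta(L)$. Then sum
over $u$ by Lemma \ref{l:occ} for the pair $(x,v)$, and over $v$ by the
same lemma for the pair $(x,z)$. \qed

The left side above is the expected number of jumps of length at least
$L$ that the bridge makes inside $B(y,m)$. We now apply this on all
dyadic scales about $y$.

\begin{prop}\label{p:avoid}
If $n\ge1$ and $(x|z)_y\le n/4$, then
$$
\P_{x,z}\big(\mbox{the path avoids }B(y,n)\big)\le\omega(n)
:=C\sum_{m\in\{2n,4n,8n,\dots\}}
\Big(m^{2b}\theta(m/4)+m^be^{-\alpha m/8}\Big).
$$
\end{prop}
\pf Consider a path from $x$ to $z$ which avoids $B(y,n)$. It has at
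least one step, since otherwise $d(x,y)=(x|z)_y\le n/4$. For each step
$(u,v)$ there is a unique $m\in\{2n,4n,\dots\}$ with
$$
m/2<\max\{d(y,u),d(y,v)\}\le m .
$$
Call the step {\it long} if $d(u,v)\ge m/4$. By Lemma \ref{l:four}, the
probability that the path avoids $B(y,n)$ and has a long step is at most
$C\sum_mm^{2b}\theta(m/4)$.

A step which is not long satisfies
$$
(u|v)_y\ge\max\{d(y,u),d(y,v)\}-d(u,v)>m/4 .
$$
If no step is long, Lemma \ref{l:geo}(1) therefore gives
$$
e^{-\alpha n/4}\le e^{-\alpha(x|z)_y}
\le2\sum_mN(B(y,m))\,e^{-\alpha m/4}.
$$
As $n/4\le m/8$, this implies $1\le2\sum_mN(B(y,m))e^{-\alpha m/8}$. By
Markov's inequality and Lemma \ref{l:occ}, the last event has
probability at most $C\sum_mm^be^{-\alpha m/8}$. \qed

\noindent{\bf Proof of Theorem \ref{t:weak}(1).} Since $\theta$ is
non-increasing, the assumption $\sum n^{2b-1}\theta(n)<\infty$ implies
that $\omega(n)\to0$. Fix $n$ with $\omega(n)\le1/2$. If $y$ is on a
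geodesic from $x$ to $z$, then Proposition \ref{p:avoid}, (\ref{visit})
and (\ref{H}) give
$$
\frac12\le\E_{x,z}N(B(y,n))\le C\,\frac{G(x,y)G(y,z)}{G(x,z)}.
$$
\qed

\noindent{\bf Proof of Theorem \ref{t:weak}(2).} By Cauchy's
condensation test, replacing $\vartheta(n)$ by
$\min\{\vartheta(n),n^{-2}\}$ keeps the series divergent. So we may
assume that $\vartheta$ is summable. Fix $h\in\Gamma$ of infinite order
and put $\vartheta_n:=\vartheta(n|h|)$. Then $\sum n\vartheta_n=\infty$
and $\vartheta_n\le\vartheta(|h^n|)$.

Let $\mu_0$ be the uniform measure on $S$. By Kesten's theorem, its
convolution norm $\|\mu_0\|$ is less than $1$. Put
$C_0:=2/(1-\|\mu_0\|)$ and choose $\eta\in(0,1)$ with
$\eta C_0\sum\vartheta_n\le1/4$. The set
$$
{\cal T}:=\{(t_n)_{n\ge1}:\ 0\le t_n\le\eta C_0\vartheta_n\}
$$
is compact and convex in $\ell^1$. For $t\in{\cal T}$ let
$$
\mu_t:=\Big(1-2\sum_nt_n\Big)\mu_0
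+\sum_nt_n(\delta_{h^n}+\delta_{h^{-n}}).
$$
Then $\|\mu_t\|\le(1+\|\mu_0\|)/2$. So the Green function $G^t$ of
$\mu_t$ is bounded by $C_0$ and depends continuously on $t$. By
Schauder's theorem, the map $t\mapsto(\eta\vartheta_nG^t(e,h^n))_n$ has
a fixed point in ${\cal T}$. The corresponding measure $\mu$ is
symmetric and admissible. It satisfies $\theta(n)\le\vartheta(n)$ for
$n\ge2$, and
\begin{equation}\label{sat}
\mu(h^n)\ge\eta\,\vartheta_n\,G(e,h^n),\qquad n\ge1 .
\end{equation}

Suppose that (\ref{A}) holds. Since $n\mapsto h^n$ is a quasi-geodesic,
(\ref{A2}) applies to $h^i,h^j,h^l$ for all $i\le j\le l$, with uniform
constants. Consider the bridge from $h^{-k}$ to $h^k$. Let $J$ be the
number of its jumps from some $h^i$ with $-k\le i\le0$ to some $h^j$
with $0<j\le k$. By (\ref{A2}) and (\ref{sat}),
$$
\E J=\sum_{i,j}
\frac{G(h^{-k},h^i)\,\mu(h^{j-i})\,G(h^j,h^k)}{G(h^{-k},h^k)}
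\ge c\sum_{i,j}\vartheta_{j-i}\ge c\sum_{n\le k}n\vartheta_n .
$$
On the other hand, every such jump after the first requires a further
visit to one of the points $h^i$. By the Markov property, (\ref{A2}) and
Lemma \ref{l:H},
$$
\E J\le1+\max_j\sum_i\frac{G(h^j,h^i)G(h^i,h^k)}{G(h^j,h^k)}
\le1+C\sum_{n\ge1}H(h^n)\le C .
$$
Letting $k\to\infty$ gives a contradiction. \qed

\begin{remark}{\rm
If $\mu$ has finite support, then $\theta(t)=0$ for large $t$, and we
recover the inequalities (\ref{A}) of \cite{A2} and \cite{G1}.}
\end{remark}

\section{Strong Ancona inequality}

In this section we prove Theorem \ref{t:main}. In the next lemma and
proposition we assume (a). Then $\omega(n)\le Ce^{-cn}$, and (\ref{A2})
and Lemma \ref{l:H} are available. We fix a geodesic $\gamma$ with level
function $\lambda$. The lemma says that a bridge is unlikely to go far
back or to skip many levels.

\begin{lemma}\label{l:over}
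Let $s\ge0$.
\begin{description}
\item{(1)} If $\lambda(v),\lambda(z)\ge i+s$, then
$G(v,\gamma_i)G(\gamma_i,z)\le Ce^{-cs}G(v,z)$.
\item{(2)} Suppose $\lambda(u)<t$ and $\lambda(z)\ge t+s$. If $T$ is
the first time at which $\lambda(X_T)\ge t$, then
$\P_{u,z}(\lambda(X_T)\ge t+s)\le Ce^{-cs}$.
\end{description}
\end{lemma}
\pf Both statements are trivial for bounded $s$, the first by
(\ref{3G}). So let $s$ be large.

(1) Put $j:=\lfloor i+s\rfloor-D$. By Lemma \ref{l:geo}(2) and
(\ref{A2}),
$$
G(v,\gamma_i)G(\gamma_i,z)
\le C\,G(v,\gamma_j)\,H(\gamma_i^{-1}\gamma_j)\,G(\gamma_j,z).
$$
Now use (\ref{3G}) and Lemma \ref{l:H}.

(2) Put $i:=\lfloor t+s/2\rfloor$ and $B:=B(\gamma_i,\eta s)$, where
$\eta\in(0,1/4]$ is chosen below. Since $\lambda\ge t$ on $B$, the path
does not visit $B$ before $T$. So on the event in question, either the
path avoids $B$, or it visits $B$ after being at a point $v$ with
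$\lambda(v)\ge t+s$. By Lemma \ref{l:geo}(2) and Proposition
\ref{p:avoid}, the first alternative has probability at most
$Ce^{-c\eta s}$. By (\ref{H}) and part (1), the second has probability
at most
$$
\sup_v\sum_{w\in B}\frac{G(v,w)G(w,z)}{G(v,z)}
\le Ce^{C\eta s}e^{-cs/2}.
$$
It remains to choose $\eta$ small. \qed

\begin{prop}\label{p:suff}
Condition (a) implies (b).
\end{prop}
\pf We may assume that $t$ in (\ref{SA}) is an integer. Fix $z,z'$ with
$\lambda(z),\lambda(z')\ge t$. Let $M>2D$ be a large integer, chosen
below; the constants $c,C$ do not depend on it until then. Put
$t_k:=t-2D-kM$ for $k\ge0$, and
$$
\psi(u):=\frac{G(u,z')}{G(u,z)}\cdot
\frac{G(\gamma_{t-D},z)}{G(\gamma_{t-D},z')}.
$$
By Lemma \ref{l:geo}(2) and (\ref{A2}), $\psi\asymp1$ on
$\{\lambda<t_0\}$. For those $k$ with $t_k>0$, let $I_k$ be the smallest
closed interval containing $\psi(\{\lambda<t_k\})$, and let $O_k$ be its
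length. The intervals decrease with $k$. We will show that $O_k$ decays
geometrically.

Let $k\ge2$, $\lambda(u)<t_k$ and $w:=\gamma_{t_k+D}$. Let $T$ be the
hitting time of $\{w\}\cup\{\lambda\ge t_{k-1}\}$. This set contains $z$
and $z'$. Decomposing paths at $T$ gives
\begin{equation}\label{mart}
\P_{u,z}(X_T=v)\,\psi(v)=\psi(u)\,\P_{u,z'}(X_T=v)
\quad\mbox{for all }v.
\end{equation}
In particular, $\psi(u)=\E_{u,z}\psi(X_T)$.

By Lemma \ref{l:geo}(2), (\ref{A2}) and (\ref{visit}), the bridge from
$u$ to $z$ visits $w$ with probability at least some $2c_1\in(0,1)$
independent of $M$. By Lemma \ref{l:over}(1), it does so after reaching
$\{\lambda\ge t_{k-1}\}$ with probability at most $Ce^{-cM}$. Hence, for
large $M$,
\begin{equation}\label{doeb}
\P_{u,z}(X_T=w)\ge c_1 .
\end{equation}

Next we estimate $\Delta:=\E_{u,z}\,{\rm dist}(\psi(X_T),I_{k-2})$. The
distance is zero if $\lambda(X_T)<t_{k-2}$. If
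$t_{k-j+1}\le\lambda(X_T)<t_{k-j}$ with $3\le j\le k$, it is at most
$O_{k-j}$, and this event has probability at most $Ce^{-c(j-2)M}$ by
Lemma \ref{l:over}(2). If $\lambda(X_T)\ge t_0$, it is at most
$\psi(X_T)+C$. By (\ref{mart}) and Lemma \ref{l:over}(2), applied to
both $z$ and $z'$, this last case contributes at most $Ce^{-c(k-1)M}$
to $\Delta$.

By (\ref{doeb}), $\psi(u)$ is within distance $\Delta$ of the interval
$c_1\psi(w)+(1-c_1)I_{k-2}$, which does not depend on $u$. Therefore
$$
O_k\le(1-c_1)O_{k-2}+C\sum_{j=3}^ke^{-c(j-2)M}O_{k-j}+Ce^{-c(k-1)M}.
$$
Choose $q\in(0,1)$ such that $\nu:=1-(1-c_1)q^{-2}>0$. Then fix $M$ so
large that
$$
C\sum_{j\ge3}e^{-c(j-2)M}q^{-j}\le\frac\nu2
\quad\mbox{and}\quad
Ce^{-c(k-1)M}\le\frac\nu2\,q^k\quad\mbox{for all }k\ge2 .
$$
Take a constant $A\ge1$ with $O_0\le Aq$. Induction gives $O_k\le Aq^k$.
The ratio in (\ref{SA}) equals $\psi(x')/\psi(x)$, so (\ref{SA}) follows
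by taking the largest $k$ with $t_k>s$. \qed

For the converse we recover $\mu(g)$ from $G$ by inverting a finite
Green matrix. This step needs no symmetry, even at $r=R$.

\begin{prop}\label{p:nec}
Let $0<r\le R$. Condition (c) implies (a).
\end{prop}
\pf Let $\gamma_0=e,\dots,\gamma_n=g$ be a geodesic, and put
$L(i,j):=\log G(\gamma_i,\gamma_j)$. By (\ref{H}), $K(x,\cdot)\asymp1$
for $x\in S$. Apply (c) to these finitely many $x$ and translate by
$\gamma_i$. Since $(\gamma_j|\gamma_{j+1})_{\gamma_i}=j-i$, we get
$$
|L(i+1,j)-L(i,j)-L(i+1,j+1)+L(i,j+1)|\le Ce^{-c(j-i)},
\qquad0\le i<j<n .
$$
Summing over a rectangle, we see that
$E(i,j):=L(i,j)-L(0,j)-L(i,n)+L(0,n)$ satisfies
\begin{equation}\label{E}
|E(i,j)|\le Ce^{-c(j-i)},\qquad0\le i\le j\le n .
\end{equation}

For $0\le i,j\le n$ put
$$
Q(i,j):=\P_{\gamma_i,g}(\mbox{visit }\gamma_j)
=\frac{G(\gamma_i,\gamma_j)\,G(\gamma_j,g)}{G_0\,G(\gamma_i,g)},
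\qquad\beta_j:=Q(0,j).
$$
Then $Q(i,j)=\beta_je^{E(i,j)}$ for $i\le j$. As $Q(j,j)=1$, there is
$c_2\in(0,1)$ with $c_2\le\beta_j\le1$. The lower bound, for arbitrary
$g$, is (\ref{A}), so Lemma \ref{l:H} applies. For $i>j$ we have
$Q(i,j)Q(j,i)=G_0^{-2}H(\gamma_j^{-1}\gamma_i)$ and $Q(j,i)\ge c$.
Together with (\ref{E}), this gives
\begin{equation}\label{Q}
|Q(i,j)-\beta_j1_{\{i<j\}}|\le Ce^{-c|i-j|},\qquad i\ne j .
\end{equation}

Let $M$ be a large integer. We may assume that $n\ge M$. Put
$k:=\lfloor n/M\rfloor$, $i_l:=lM$ for $0\le l<k$, and $i_k:=n$. Write
the matrix ${\bf Q}:=(Q(i_l,i_m))_{0\le l,m\le k}$ as
$$
{\bf Q}={\bf I}+{\bf W}+{\bf Z},\qquad
{\bf W}_{lm}:=\beta_{i_m}1_{\{l<m\}} .
$$
The matrix ${\bf Z}$ has zero diagonal, and
$|{\bf Z}_{lm}|\le Ce^{-cM|l-m|}$ by (\ref{Q}). The inverse of
${\bf I}+{\bf W}$ is upper triangular with unit diagonal. Expanding
$\sum_j(-{\bf W})^j$ shows that
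$$
({\bf I}+{\bf W})^{-1}_{lm}=-\beta_{i_m}\prod_{l<j<m}(1-\beta_{i_j}),
\qquad l<m .
$$
Fix $q>1$ with $q(1-c_2)<1$, and use the submultiplicative norm
$$
\|{\bf A}\|_q:=\max_l\sum_m|{\bf A}_{lm}|\,q^{m-l}.
$$
Then $\|({\bf I}+{\bf W})^{-1}\|_q\le C_1$ with $C_1$ independent of $M$
and $g$. We fix $M$ so large that $\|{\bf Z}\|_q\le1/(2C_1)$. By the
Neumann series, $\|{\bf Q}^{-1}\|_q\le2C_1$. In particular,
\begin{equation}\label{Qinv}
|({\bf Q}^{-1})_{0k}|\le2C_1q^{-k}.
\end{equation}

Finally, let ${\bf G}_{lm}:=G(\gamma_{i_l},\gamma_{i_m})$. Let
${\bf p}_{lm}$ be the total weight of the paths from $\gamma_{i_l}$ to
$\gamma_{i_m}$ which have at least one step and no intermediate point in
$\{\gamma_{i_0},\dots,\gamma_{i_k}\}$. Then
${\bf G}={\bf I}+{\bf p}{\bf G}$, so ${\bf G}^{-1}={\bf I}-{\bf p}$. The
matrix $G_0{\bf Q}$ is conjugate to ${\bf G}$ by the diagonal matrix
with entries $G(\gamma_{i_l},g)$. Hence
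$$
|({\bf Q}^{-1})_{0k}|=\frac{G_0^2\,{\bf p}_{0k}}{G(e,g)}
\ge\frac{r\mu(g)}{G(e,g)} .
$$
Now (a) follows from (\ref{Qinv}), since $k\ge|g|/M-1$. \qed

\noindent{\bf Proof of Theorem \ref{t:main}.} By Propositions
\ref{p:suff} and \ref{p:nec}, it remains to show that (b) implies (c).
Take a geodesic from $e$ to $z$. Then $\lambda(e)=0$,
$\lambda(x)\le|x|$ and $\lambda(z)\ge\lambda(z')=(z|z')_e$. If
$(z|z')_e\ge|x|+C$, then (\ref{SA}) with $x'=e$ gives
$$
|K(x,z)/K(x,z')-1|\le Ce^{-\eps((z|z')_e-|x|)}.
$$
Since $K(x,\cdot)\le e^{C|x|}$ by (\ref{H}), this proves (c). \qed

\section{Concrete sufficient conditions and the Martin boundary}

We first record what Theorem \ref{t:main} says in terms of $\mu$ alone.
In parts (1) and (3) below, $r=R$ is permitted when $\mu$ is symmetric.

\begin{corollary}\label{c:concrete}
\begin{description}
\item{(1)} Suppose that $\mu(s)\ge e^{-\kappa}$ for all $s\in S$ and
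that $\mu(g)\le Ce^{-\kappa'|g|}$ for some $\kappa'>\kappa$. Then
(\ref{A}) and (\ref{SA}) hold for $1\le r<R$.
\item{(2)} If (\ref{SA}) holds at $r=1$, then
$\sum_g\mu(g)e^{\eps|g|}<\infty$ for some $\eps>0$.
\item{(3)} If (\ref{SA}) holds at $r_0<R$, then it holds for
$r_0\le r<R$.
\end{description}
\end{corollary}
\pf (1) The weight of a geodesic path shows that
$G(e,g)\ge e^{-\kappa|g|}$, so (a) holds.

(2) Fix $t\in(1,R)$. For $|g|=n\ge1$ we have
$\mu^{*k}(g)\le t^{-k}G_t(e,g)\le t^{-k}e^{Cn}$, and there are at most
$e^{Cn}$ such $g$. We use this for $k\ge C'n$ with $C'$ large, and use
$\sum_g\mu^{*k}(g)=1$ for smaller $k$. This gives
$\sum_{|g|=n}G(e,g)\le Cn$. By (a),
$\sum_{|g|=n}\mu(g)\le Cne^{-\eps n}$.

(3) Since $G_r$ increases with $r$, condition (a) is preserved. \qed

By (\ref{H}), every admissible measure with superexponential tails
satisfies (a). So Theorem \ref{t:main} covers the measures for which
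(\ref{SA}) was proved in \cite{G2}.

\begin{remark}\label{r:tree}{\rm
Theorem \ref{t:weak} reaches measures with no exponential moment. Let
$\Gamma$ be a free group whose Cayley tree has degree $q+1$, and let
$r=1$. Let $\mu$ be radial with finite first moment. Write $p_n$ for the
$\mu$-mass of the sphere of radius $n$, and $U_n$ for the sum of
$G(e,\cdot)$ over this sphere. A Busemann function maps the walk to a
random walk on ${\bf Z}$ whose step $Y$ satisfies $\E q^{-Y}=1$, and so
has positive mean. The $n$-th horosphere contains a proportion
$\asymp q^{-j}$ of the sphere of radius $n+2j$. The renewal theorem thus
gives $\sum_{j\ge0}q^{-j}U_{n+2j}\asymp1$, and with (\ref{H}) this
yields $U_n\asymp1$. Hence $\mu(g)/G(e,g)\asymp p_{|g|}$. So (\ref{A})
holds if $p_n\le Cn^{-2-\eta}$ with $\eta>0$, while (\ref{SA}) holds
exactly when $p_n$ decays exponentially. The Martin boundary of such
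walks was studied in \cite{CS}.}
\end{remark}

A function $f\ge0$ is {\it harmonic} if $f(x)=\sum_vp(x,v)f(v)$ for all
$x$. Such a function satisfies $G(x,y)f(y)\le G_0f(x)$, and therefore
the Harnack inequality. The Martin compactification is the smallest
compactification of $\Gamma$ to which all the functions $K(x,\cdot)$
extend continuously.

\begin{thm}\label{t:martin}
Under the assumptions of Theorem \ref{t:weak}(1), and in particular
under those of Theorem \ref{t:main} with (a), the limit
$K(\cdot,\xi):=\lim_{z\to\xi}K(\cdot,z)$ exists for every
$\xi\in\partial\Gamma$. These limits are distinct minimal harmonic
functions. Thus the Martin compactification is
$\Gamma\cup\partial\Gamma$, and the minimal Martin boundary is
$\partial\Gamma$.
\end{thm}
\pf Let $z_j\to\xi$. By (\ref{H}) we may pass to a subsequence along
which $K(\cdot,z_j)$ converges pointwise to some $h$ with $h(e)=1$.

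We first show that $h$ is harmonic. For $z\ne x$ we have
$G(x,z)=\sum_vp(x,v)G(v,z)$. By Lemma \ref{l:occ},
$$
\sum_{d(x,v)\ge L}\frac{p(x,v)G(v,z)}{G(x,z)}
\le C\sum_{m\in\{L,2L,4L,\dots\}}m^b\theta(m).
$$
This tends to $0$ as $L\to\infty$, uniformly in $z$. So we may pass to
the limit along $z_j$.

Let $\gamma$ be a geodesic ray from $e$ to $\xi$, and let $k\ge|x|+D$.
Apply Lemma \ref{l:geo}(2) to $\gamma_0,\dots,\gamma_{k+2D}$. For large
$j$ it shows that $(x|z_j)_{\gamma_k}$ and $(e|z_j)_{\gamma_k}$ are at
most $2\delta$. By (\ref{A2}),
\begin{equation}\label{cmp}
h(x)\asymp K(x,\gamma_k),\qquad h(\gamma_k)\,G(e,\gamma_k)\asymp1,
\qquad k\ge|x|+D .
\end{equation}

Next we show that $h$ is minimal. Let $f$ be harmonic with $0\le f\le h$
and $f\not\equiv0$, so that $f(e)>0$. Choose $n\ge1+8\delta$ with
$\omega(n)\le f(e)/2$. For $k\ge D$ put $B:=B(\gamma_k,n)$, and let
$F(u)$ be the total weight of the paths from $e$ which end at their
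first visit to $B$, at the point $u$. By Proposition \ref{p:avoid},
$$
1-\sum_{u\in B}F(u)h(u)
=\lim_j\P_{e,z_j}(\mbox{the path avoids }B)\le f(e)/2 .
$$
Since $h-f$ is non-negative and harmonic,
$\sum_uF(u)(h-f)(u)\le1-f(e)$. It follows that
$\sum_uF(u)f(u)\ge f(e)/2$. As $F(u)\le G(e,u)$, the Harnack inequality
gives $G(e,\gamma_k)f(\gamma_k)\ge c_f$, where $c_f>0$ depends on $f$
but not on $k$. By (\ref{cmp}), for every $x$ and large $k$,
$$
f(x)\ge G_0^{-1}G(x,\gamma_k)f(\gamma_k)
\ge G_0^{-1}c_fK(x,\gamma_k)\ge c\,c_f\,h(x).
$$
So every non-zero harmonic minorant of $h$ dominates a positive multiple
of $h$. With $t:=\inf f/h$, this is impossible for $f-th$, and hence
$f=th$.

By (\ref{cmp}), any two subsequential limits at $\xi$ are comparable.
They are minimal and equal to $1$ at $e$, so they coincide. Thus
$K(\cdot,\xi)$ exists.

Finally, let $z'_j\to\xi'\ne\xi$. Then $(\gamma_k|z'_j)_e$ is bounded
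for large $k$ and $j$. By (\ref{A2}) and Lemma \ref{l:H},
$$
K(\gamma_k,\xi')\,G(e,\gamma_k)\le CH(\gamma_k)\to0 ,
$$
with $C$ depending on $\xi$ and $\xi'$. Comparing with (\ref{cmp}), we
see that $K(\cdot,\xi')\ne K(\cdot,\xi)$. So the identity of $\Gamma$
extends to a continuous bijection from $\Gamma\cup\partial\Gamma$ to the
Martin compactification. By compactness it is a homeomorphism. \qed

\section{Extension}

For $r<R$, the proof of (\ref{A}) does not use group invariance. Let
${\cal X}$ be a connected hyperbolic graph of bounded degree, and let
$p(u,v)\ge0$ be a kernel on ${\cal X}$. Put $G^{(t)}:=\sum_nt^np^n$ and
$G:=G^{(1)}$. Consider the following conditions.
\begin{description}
\item{(C1)} $G(u,v)\ge c$ whenever $u$ and $v$ are neighbors.
\item{(C2)} $\sup_uG^{(t)}(u,u)<\infty$ for some $t>1$.
\item{(C3)} $p(u,v)\le\theta(d(u,v))\,G(u,v)$ for $u\ne v$, where
$\theta$ is non-increasing and $\sum_nn\theta(n)<\infty$.
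\end{description}

\begin{thm}
Under (C1)--(C3), Ancona's inequality (\ref{A}) holds on ${\cal X}$.
\end{thm}
\pf By (C2), the inequality (\ref{3G}) holds for both $G$ and $G^{(t)}$,
with a uniform constant in place of $G_0$. With (C1), this gives
(\ref{H}) for both kernels. The first part of the proof of Lemma
\ref{l:occ} uses nothing else, so that lemma holds with $b=1$. Lemma
\ref{l:four} follows from (C3), and Proposition \ref{p:avoid} needs in
addition only (\ref{hyp}). Since the degree is bounded, balls of a fixed
radius have bounded size, and we conclude as in the proof of Theorem
\ref{t:weak}(1). \qed

\end{document}
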